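\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{rem}[theorem]{Remark}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\mh}{\mu hom}
\newcommand{\RG}{R\Gamma}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Perf}{Perf}
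\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{A vanishing theorem for the index of a contact transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A contact transformation $S^*X\to S^*Y$ between the cosphere bundles of closed manifolds is quantized by Fredholm Fourier integral operators. Weinstein asked whether it can be quantized by a unitary operator, that is, whether the index is zero.

We prove that it is whenever $\dim X\geq 4$, $\pi_1(X)$ is finite, and $\pi_2(X)$ is infinite or of even order. The key tools are a twisted sheaf quantizing the transformation, and a signature analogue of Kashiwara's index theorem. We also show that on other contact manifolds the corresponding index can be non-zero.
\end{abstract}

\section{Introduction}
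Let $(M,E)$ be a closed, co-oriented contact manifold. A compact group of contactomorphisms whose orbits are transverse to $E$ can be quantized: it acts on the kernel and cokernel of a transversally elliptic operator, and Fitzpatrick \cite{Fi} computes the resulting character. A single contactomorphism will usually lie in no compact group. Its quantization is then only a Fredholm operator, whose index obstructs a unitary quantization.

In the basic case, $X$ and $Y$ are closed connected manifolds of dimension $n$, $M=S^*X$, and
\begin{equation*}
\phi:S^*X\rightarrow S^*Y
\end{equation*}
is a {\em contact transformation}, meaning a contactomorphism which preserves co-orientations. We also write $\phi$ for the corresponding homogeneous symplectomorphism $T^*X\setminus 0\to T^*Y\setminus 0$. It is quantized by elliptic Fourier integral operators $\Phi:L^2(X)\to L^2(Y)$ of order zero. Weinstein \cite{We1} asked whether $\Phi$ can be chosen unitary, and showed that this amounts to the vanishing of the index; see \cite{We2} for the history.

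Atiyah and Weinstein conjectured a formula for this index in terms of the closed manifold
\begin{equation*}
Z_\phi=D^*X\cup_\phi (-D^*Y)
\end{equation*}
obtained by gluing the two disc bundles. It was proved by Epstein and Melrose \cite{EM} for $X=Y$, and by Leichtnam, Nest and Tsygan \cite{LNT} in general:
\begin{equation}\label{AW}
\ind(\Phi)=\pm\int\limits_{Z_\phi}e^{\theta}\hat{A}(Z_\phi),
\end{equation}
where $\theta\in H^2(Z_\phi;\C)$ depends on the symbol of $\Phi$ and vanishes on each half of $Z_\phi$. Extensions are given in \cite{Ep,BLTW,Fam}. Epstein and Melrose also define an index for a contactomorphism of any $(M,E)$, the {\em contact degree}, and identify it with the index of the Spin$^c$-Dirac operator on the mapping torus.

Formula (\ref{AW}) does not answer Weinstein's question. It gives zero when $n$ is odd and $\theta=0$, and Zelditch \cite{Ze} found index zero in related examples. In general, however, differential topology puts no such restriction on the right-hand side. For instance, it follows from work of Frenck \cite{Fr} that $S^*\C P^m$, for $m\geq 3$, has diffeomorphisms $\phi$ with $\hat{A}(Z_\phi)\neq 0$. We know of no earlier vanishing theorem which uses contact rigidity.

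Our approach is to quantize $\phi$ a second time, by a sheaf $K$ on $X\times Y$. For contact isotopies this was done by Guillermou, Kashiwara and Schapira \cite{GKS}, but we have no isotopy. We combine Guillermou's doubling construction \cite{Gu} with two ideas from Floer theory: Reeb trajectories of high index do not see the filling \cite{CO}, and a twist by a class which is non-zero on $\pi_2$ kills the contribution of the zero section \cite{Ri,AFO}.

The complex $\mh(K,K)$ is Verdier self-dual, and so has an $L$-class in the sense of Cappell and Shaneson \cite{CS}. In Theorem \ref{sig} we show that this class is determined by the characteristic cycle of $K$. The proof uses a characteristic cycle with values in algebraic $K$-theory, in the spirit of Beilinson \cite{Be}. Pushing $\mh(K,K)$ forward to $T^*X$ and to $T^*Y$, we obtain:

\begin{theorem}\label{top}
Let $X$ be simply connected, of dimension $n\geq 4$, and suppose that $\pi_2(X)$ is infinite or of even order. For every contact transformation $\phi:S^*X\to S^*Y$ there is a ring isomorphism
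\begin{equation*}
H^*(Z_\phi;\Q)\cong H^*(Z_{\rm id};\Q)
\end{equation*}
preserving the fundamental class and the Pontryagin classes, where $Z_{\rm id}$ is the double of $D^*X$.
\end{theorem}

This leads to our main result:

\begin{theorem}\label{main}
Let $X$ have dimension $n\geq 4$. Suppose that $\pi_1(X)$ is finite, and that $\pi_2(X)$ is infinite or of even order. Then for every $Y$ and every contact transformation $\phi:S^*X\to S^*Y$ we have
\begin{equation*}
\ind(\Phi)=0.
\end{equation*}
Hence $\phi$ is quantized by a unitary Fourier integral operator.
\end{theorem}

In dimensions $n\geq 4$ the theorem covers every simply connected manifold with $b_2>0$, in particular every simply connected K\"ahler or symplectic manifold, and every simply connected manifold which is not spin. We do not settle Weinstein's question when $\pi_1(X)$ is infinite, or when $\pi_2(X)$ is finite of odd order.

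The vanishing does not extend to all contact manifolds. The following consequence of the $h$-principle of Borman, Eliashberg and Murphy \cite{BEM} is proved in Section \ref{ex}.

\begin{proposition}\label{nonzero}
In every odd dimension $\geq 5$ there is a closed contact manifold with a contactomorphism of contact degree $2$.
\end{proposition}

\section{Twisted sheaves on Legendrian spheres}\label{spheres}
By a sheaf we mean an object of the derived $\infty$-category of sheaves of $\Q$-vector spaces. All functors, including $\Hom$, are derived, and our terminology is that of \cite{KS}. Thus $D'F=\sHom(F,\Q)$, the microsupport of $\Q_{\{z\geq 0\}}$ points in the direction $dz$, and constructible means $\R$-constructible. Manifolds are given real analytic structures.

Let $Y$ be a closed oriented $n$-manifold and $\Lambda\subset S^*Y$ a closed Legendrian submanifold. We write $\Sh_\Lambda(Y)$ for the sheaves whose microsupport lies in the union of the zero section and the cone over $\Lambda$. Such a sheaf is {\em simple} if its microstalks along $\Lambda$ have total dimension one. It is enough to check this at one point of each component.

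\begin{definition}
A {\bf twist} on $Y$ is a $\Q^\times$-gerbe. A {\bf twisted sheaf} is a sheaf twisted by this gerbe: it is given by sheaves on the sets of a good cover, with gluing maps which satisfy the cocycle condition up to a cocycle representing the twist in $H^2(Y;\Q^\times)$.
\end{definition}

Local notions, such as the microsupport, make sense for twisted sheaves. If $F$ and $G$ have the same twist, then $\sHom(F,G)$, $D'F\otimes G$ and $\mh(F,G)$ are ordinary sheaves. We will use the following four results.

\begin{enumerate}
\item[(S1)] \cite[\S 3]{GKS} A smooth family of contactomorphisms of $S^*Y$, parametrized by a ball $B$ and containing the identity, acts by equivalences on sheaves, compatibly with microsupports. In particular, let $\Lambda_b$, $b\in B$, be a family of Legendrians, and let $\boldsymbol{\Lambda}\subset S^*(B\times Y)$ be the Legendrian which it sweeps out, called its {\em movie}. Then restriction $\Sh_{\boldsymbol{\Lambda}}(B\times Y)\to\Sh_{\Lambda_b}(Y)$ is an equivalence which preserves simplicity.

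\item[(S2)] (Tamarkin; see \cite[\S 1]{GS}.) Let $p:Y\times\R\to Y$ be the projection. If $(y,\eta)$ is in the microsupport of $p_!\bG$, then the microsupport of $\bG$ contains points $(y_j,t_j;\eta_j,\tau_j)$ with $(y_j,\eta_j)\to(y,\eta)$ and $\tau_j\to 0$.

\item[(S3)] \cite[\S\S 3.4, 4.4]{KS} For constructible $F$ and $G$, the restriction of $\mh(F,G)$ to the zero section is $\sHom(F,G)$, and there is a triangle
\begin{equation}\label{sato}
D'F\otimes G\to\sHom(F,G)\to\dot\pi_*\mh(F,G),
\end{equation}
where $\dot\pi:T^*Y\setminus 0\to Y$. Moreover, $\RG(Y;D'F\otimes G)\cong\Hom(G,F)^*[-n]$.

\item[(S4)] (Doubling, \cite[Parts X, XI]{Gu}, \cite{NS,KL}.) Suppose $H^1(\Lambda;\Z)=H^2(\Lambda;\Q^\times)=0$. Then there is a simple microlocal sheaf $A$ along $\Lambda$. If $\Lambda_\epsilon$ is a small positive push-off of $\Lambda$ and $A_\epsilon$ is the transport of $A$, there is a sheaf in $\Sh_{\Lambda\cup\Lambda_\epsilon}(Y)$ which is microlocally $A$ along $\Lambda$ and $A_\epsilon[-1]$ along $\Lambda_\epsilon$. The model is $\Q_{\{0\leq z<\epsilon\}}$.
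\end{enumerate}

\begin{remark}
These statements hold, with the same proofs, for sheaves with a twist coming from $Y$. Indeed, (S2) and (S3) are local on $Y$, apart from Verdier duality for an ordinary sheaf. The kernels in (S1) are composites of kernels supported near the diagonal, where the two pull-backs of the twist are canonically identified. The sheaf in (S4) is glued from local pieces which depend functorially on $A$.
\end{remark}

The reason for twisting is the following.

\begin{lemma}\label{noloc}
Let $Y$ be simply connected, with a non-trivial twist.
\begin{enumerate}
\item Every locally constant twisted sheaf is zero.
\item If $\Lambda$ is analytic, every simple twisted sheaf $F\in\Sh_\Lambda(Y)$ is constructible.
\end{enumerate}
\end{lemma}

\begin{proof}
The twist is a non-trivial homomorphism $\pi_2(Y)\to\Q^\times$. For a twisted local system with values in any $\Q$-linear abelian category, transport over a $2$-sphere shows that each value of this homomorphism acts as the identity on the stalk. Hence the stalk is zero. Applying this to cohomology sheaves gives (1).

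In (2), $F$ is locally constant on the open simplices of a triangulation \cite[\S 8.4]{KS}. Each generization map is a restriction from a small ball to a smaller one. If we interpolate between the two balls generically, the microlocal Morse lemma builds the cone of this map from finitely many microstalks. So each cohomology sheaf of $F$ is a twisted local system with values in vector spaces modulo finite-dimensional ones, and all but finitely many are twisted local systems of vector spaces. By the first paragraph, the stalks of $F$ have finite total dimension.
\end{proof}

\begin{definition}
A Legendrian isotopy $\Lambda_t$, $t\geq 0$, with $\Lambda_0=\Lambda$ is {\bf admissible} if:
\begin{enumerate}
\item its movie satisfies $\tau\leq -c|\eta|$ for some constant $c>0$;
\item each bounded interval contains only finitely many times $t>0$ at which $\Lambda_t$ meets $\Lambda$, and at each common point the two tangent spaces are transverse in the contact hyperplane.
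\end{enumerate}
These common points are called {\bf crossings}.
\end{definition}

The crossings at a given time $t_0$ can be put in a normal form, by applying one contact isotopy to all the $\Lambda_t$. Contact isotopies realize every linear symplectic automorphism of the contact hyperplane at a point, so we can prescribe the position of the cosphere fibre relative to the two tangent spaces. For dimension reasons we can also move the rest of $\Lambda\cup\Lambda_{t_0}$ off that fibre. Each crossing then lies over the centre of its own box, with co-ordinates $(w,z)\in\R^{n-1}\times\R$, in which the fronts of $\Lambda$ and $\Lambda_t$ are
\begin{equation}\label{box}
z=0\quad\text{and}\quad z=f_t(w).
\end{equation}
Both are co-oriented upwards, $\partial_tf_t>0$, and $f_{t_0}$ is negative except for a non-degenerate maximum $f_{t_0}(0)=0$.

On a smooth sheet $z=f(w)$ of the front, a simple sheaf is microlocally $\Q_{\{z\geq f\}}[a]$ for some $a\in\Z$. By \cite[\S 7.5]{KS}, these integers form a Maslov potential, or {\em grading}, of the Legendrian. Suppose that $\Lambda$ is connected and simply connected. Choose a grading, transport it continuously to $\Lambda_t$, and let $a$ and $b$ be its values on the first and second sheets in (\ref{box}). The {\em degree} of the crossing is
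\begin{equation}\label{deg}
d=n-1+a-b.
\end{equation}

\begin{remark}\label{maslov}
Since $n-1$ is the Morse index of $f_{t_0}$, (\ref{deg}) is the usual front formula for the Maslov index of two graded Lagrangian subspaces. It therefore depends on the fibration $S^*Y\to Y$ only through the $\Z$-covering which this fibration defines on the bundle of Lagrangian Grassmannians of the contact distribution. Two such coverings differ by a class in $H^1(S^*Y;\Z)$. When this group is zero, degrees are preserved by all contact transformations.
\end{remark}

\begin{lemma}\label{jump}
Let $\Lambda$ be analytic, connected and simply connected, with an admissible isotopy. Let $F,G\in\Sh_\Lambda(Y)$ be simple and constructible, with the same twist and grading. Let $G_t$ be the transport of $G$, and for $t>0$ not a crossing time put $W_t=\Hom(F,G_t)$. The $W_t$ form a directed system, constant between crossing times, and:
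\begin{enumerate}
\item $W_t\cong\Hom(F,G)$ for small $t$.
\item The cone of $W_{t_0-\delta}\to W_{t_0+\delta}$, for small $\delta$, has one summand $\Q[-d]$ for each crossing of degree $d$ at time $t_0$, and no others.
\item $\colim_t W_t\cong\RG(Y;D'F\otimes G_\infty)$, where $G_\infty$ is locally constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the isotopy to small negative $t$, and let $\bG$ be the extension of $G$ along the movie. By admissibility, the microsupports of $p^*F$ and $\bG$ meet only in the zero section. By \cite[Proposition 5.4.14]{KS},
\begin{equation*}
\sHom(p^*F,\bG)\cong p^*D'F\otimes\bG,
\end{equation*}
and the microsupport of this sheaf contains a non-zero multiple of $dt$ only at $t=0$ and over the crossings, the multiple being negative. Let $\mathcal{W}$ be its direct image on the $t$-axis. Away from these times $\mathcal{W}$ is locally constant with stalk $W_t$, and at these times its stalk agrees with the limit from the left. This defines the directed system. The costalk of $\mathcal{W}$ at $0$ is then $W_{0+}[-1]$. By base change it is also $\Hom(F,G)[-1]$, which gives (1).

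By the microlocal Morse lemma, the cone in (2) is a sum of local terms. By (S1) we may compute them in the normal form (\ref{box}), where they depend only on $F$ and $\bG$ modulo constant sheaves. So we may take $F=\Q_{\{z\geq 0\}}[a]$ and $G_t=\Q_{\{z\geq f_t\}}[b]$. The direct image of $D'F\otimes G_t$ to the $w$-space is $\Q_{\{f_t>0\}}[b-a]$. The set $\{f_t>0\}$ is empty before $t_0$, and is a small open $(n-1)$-ball afterwards. This gives (2).

Finally, $\colim_tW_t=\RG_c((0,\infty);\mathcal{W})[1]$. So (3) holds with $G_\infty=p_!(\bG_{\{t>0\}})[1]$. Extension by zero from $\{t>0\}$ adds only negative multiples of $dt$ to the microsupport, and hence $G_\infty$ is locally constant by (S2).
\end{proof}

The construction of the kernel $K$ rests on the next proposition.

\begin{proposition}\label{key}
Let $Y$ be simply connected of dimension $n\geq 4$, with a non-trivial twist. Let $\Lambda\subset S^*Y$ be an analytic Legendrian sphere with an admissible isotopy whose crossings all have degree $d\leq 0$. Then:
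\begin{enumerate}
\item There is a simple twisted sheaf $F\in\Sh_\Lambda(Y)$.
\item It is unique up to isomorphism and shift, and $\Hom(F,F)=\Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Start with the sheaf $E_\epsilon\in\Sh_{\Lambda\cup\Lambda_\epsilon}(Y)$ of (S4). We first extend it to a simple sheaf $\bE$ along the movie of $\Lambda\cup\Lambda_t$, for all $t>0$. Between crossing times this is (S1).

At a crossing time $t_0$ we use the normal form (\ref{box}). After a further contact isotopy, depending on $t$ and supported away from $\Lambda$, we may assume that for $t$ near $t_0$ the Legendrian $\Lambda_t$ moves only over a compact part of each box. This replaces $f_t$ by $\chi f_t+(1-\chi)f_{t_0}$, for a cutoff function $\chi(w)$.

For $t$ slightly less than $t_0$, the two sheets in a box are disjoint. The restriction of $E_t$ to the box is therefore a complex of representations of the $A_3$ quiver, and so is a direct sum of shifts of the sheaves
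\begin{equation*}
\Q,\quad \Q_{\{z\geq 0\}},\quad \Q_{\{z<0\}},\quad \Q_{\{z\geq f_t\}},\quad \Q_{\{z<f_t\}},\quad \Q_{\{f_t\leq z<0\}}.
\end{equation*}
The gradings of $E_t$ on the sheets $z=0$ and $z=f_t$ are $a$ and $b-1$. Those of $\Q_{\{f_t\leq z<0\}}[j]$ are $j-1$ and $j$. A summand of this last kind would give $a-b=-2$, hence $d=n-3>0$, and so does not occur. Thus in the box $E_t=E'\oplus E''$, where $E'$ is singular only along $z=0$, and $E''$ only along $z=f_t$. Leave $E'$ fixed, and move $E''$ by a compactly supported isotopy of the box which follows the graph of $f_t$. This extends $\bE$ past $t_0$. We undo the contact isotopies by (S1) and continue.

Now replace $\bE$ by its extension by zero from $\{t>\epsilon\}$, and put $F=p_!\bE[1]$. By (S2) and admissibility, $F\in\Sh_\Lambda(Y)$.

It remains to see that $F$ is simple. By applying a contact isotopy at the outset, we may assume that on some small open subset of $Y$ the front of $\Lambda$ is a single sheet $z=0$, co-oriented by $dz$, and that the front of $\Lambda_\epsilon$ misses this subset. Over it we have triangles
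\begin{equation*}
\RG_{\{z\geq 0\}}\bE\to\bE\to\RG_{\{z<0\}}\bE,\qquad
\bE_{\{z>0\}}\to\RG_{\{z\geq 0\}}\bE\to\Psi,
\end{equation*}
where $\Psi=(\RG_{\{z\geq 0\}}\bE)|_{z=0}$ is the microlocalization of $\bE$ at $dz$. The movie of $\Lambda_t$ does not contain $dz$, so $\Psi$ is a shift of $\Q_{\{z=0,\,t>\epsilon\}}$. By \cite[Theorem 6.3.1]{KS}, the microsupports of $\RG_{\{z<0\}}\bE$ and $\bE_{\{z>0\}}$ lie in
\begin{equation*}
\{(\eta-s\,dz,\tau)\,:\,s\geq 0,\ \tau\leq -c|\eta|\}.
\end{equation*}
By (S2), their images under $p_!$ are microlocally zero at $dz$. Hence $F\cong p_!\Psi[1]$ microlocally at $dz$, and this is a shift of $\Q_{\{z=0\}}$.

(2) Let $F$ and $G$ be simple, and shift $G$ so that the gradings agree. Both are constructible by Lemma \ref{noloc}. By Lemmas \ref{noloc} and \ref{jump}, $\colim_tW_t=0$, while the cone of $\Hom(F,G)\to\colim_tW_t$ lies in degrees $\leq 0$. So $\Hom(F,G)$ lies in degrees $\leq 1$.

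The same holds for $\Hom(G,F)$, so by duality $\RG(Y;D'F\otimes G)$ lies in degrees $\geq n-1$. Along $\Lambda$, $\mh(F,G)$ is a local system of rank one in degree zero, which is trivial. The triangle (\ref{sato}) now gives
\begin{equation*}
H^j\Hom(F,G)\cong H^j(\Lambda;\Q)\quad\text{for } j\leq n-3.
\end{equation*}
As $n\geq 4$, we conclude that $\Hom(F,G)=\Q$. A generator is an isomorphism microlocally along $\Lambda$. Its cone is locally constant, and is therefore zero.
\end{proof}

\section{Definition of the kernel $K$}\label{kernel}
Let $X$ and $\phi$ be as in Theorem \ref{top}, and put $M=S^*X$. Since $n\geq 4$, the manifolds $X$, $M$ and $Y$ have the same $\pi_1$ and $\pi_2$. The hypothesis on $\pi_2$ says that there is a non-trivial homomorphism $\pi_2(Y)\to\Q^\times$. We fix the corresponding twist on $Y$.

Let $\Gamma\subset S^*(X\times Y)$ be the graph of $\phi$, that is, the Legendrian whose cone consists of the points $((x,-\xi),\phi(x,\xi))$. It is diffeomorphic to $M$, and is the movie of the family of Legendrian spheres
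\begin{equation*}
\Lambda_x=\phi(S^*_xX)\subset S^*Y,\qquad x\in X.
\end{equation*}
In the same way it is the movie of a family of spheres in $S^*X$ parametrized by $Y$.

\begin{definition}
A closed connected Legendrian $\Gamma\subset S^*P$ is in {\bf general position} if it is analytic, the projection $\pi:\Gamma\to P$ has finite fibres, and some fibre consists of a single point at which $\pi$ is an immersion.
\end{definition}

We may assume that the graph is in general position. Indeed, a generic generating family has only critical points of finite multiplicity. This condition and the last one in the definition are open, and Legendrians can be approximated by analytic ones \cite[Corollary 6.25]{CE}. A small perturbation of $\Gamma$ is the graph of a contact transformation isotopic to $\phi$, so $Z_\phi$ does not change.

\begin{lemma}\label{degrees}
Each $\Lambda_x$ satisfies the hypothesis of Proposition \ref{key}.
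\end{lemma}

\begin{proof}
Admissibility is preserved by $\phi$, and by Remark \ref{maslov} so are degrees. It is therefore enough to treat $S_x^*X\subset S^*X$.

Choose a metric on $X$, with geodesic flow $g_t$, and a number $r$ less than the injectivity radius. Let $x'$ be a regular value of $\exp_x$ close to $x$. Let $x(t)$ be a path of speed at most $1/2$, with $x(0)=x$ and $x(t)=x'$ for $t\geq r$. The isotopy $g_t(S^*_{x(t)}X)$ has contact Hamiltonian at least $1/2$. Its crossings are the geodesics from $x'$ to $x$ of length greater than $r$. Since $x$ and $x'$ are not conjugate, it is admissible.

We compute the degrees by applying Lemma \ref{jump} to the untwisted sheaves $F=G=\Q_x$. For small $\delta>0$ the kernel quantizing $g_\delta$ is $\Q_{\{{\rm dist}<\delta\}}[n]$. For $t=k\delta>r$, the sheaf $G_t$ is obtained by applying this kernel $k$ times to $\Q_{x'}$. Its stalk at $x$ is thus $\RG_c(U;\Q)[kn]$ for an open subset $U$ of $X^{k-1}$, and lies in degrees $\leq -n$. Hence $W_t=(G_t)_x[-n]$ lies in degrees $\leq 0$, and so does the cone of any map between two of the $W_t$. By Lemma \ref{jump}(2), all crossings have degree $d\leq 0$.
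\end{proof}

For $U\subset X$ open, consider the $\infty$-groupoid of simple objects of $\Sh_\Gamma(U\times Y)$, with the twist pulled back from $Y$. By (S1) these form a locally constant stack on $X$. By Proposition \ref{key}, its fibre is $\Z\times B\Q^\times$. Since $X$ is simply connected, we can select one component in each fibre continuously, and we obtain a $\Q^\times$-gerbe on $X$. Its tautological object is a simple sheaf
\begin{equation*}
K\in\Sh_\Gamma(X\times Y),
\end{equation*}
twisted by this gerbe as well as by the twist on $Y$. It is constructible, since $\Gamma$ is analytic and its stalks are finite-dimensional by Lemma \ref{noloc}.

Let $S\subset T^*(X\times Y)$ be the union of the zero section and the cone over $\Gamma$, and let
\begin{equation*}
\cH=\mh(K,K).
\end{equation*}
This is an ordinary sheaf on $S$. The identity of $K$ gives a map $\Q_S\to\cH$, the {\em unit}, which is an isomorphism off the zero section because $K$ is simple.

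Define $r_X:S\to T^*X$ and $r_Y:S\to T^*Y$ by sending $((x,-\xi),(y,\eta))$ to $(x,\xi)$ and $(y,\eta)$. These maps are proper. Off the zero sections they are homeomorphisms, with $r_Y\circ r_X^{-1}=\phi$.

\begin{proposition}\label{push}
The unit induces isomorphisms $\Q_{T^*X}\cong (r_X)_*\cH$ and $\Q_{T^*Y}\cong(r_Y)_*\cH$.
\end{proposition}

\begin{proof}
We need only look at the zero sections. There the two sheaves are the direct images $\mathcal{E}_X$ and $\mathcal{E}_Y$ of $\sHom(K,K)$ on $X$ and $Y$. Both are locally constant by (S1), and $\mathcal{E}_X=\Q_X$ by Proposition \ref{key}. Hence
\begin{equation*}
\RG(Y;\mathcal{E}_Y)=\Hom(K,K)=\RG(X;\Q).
\end{equation*}
The cohomology sheaves of $\mathcal{E}_Y$ are constant, since $Y$ is simply connected. If the lowest and highest are in degrees $i$ and $j$, then the lowest and highest cohomology groups of $\RG(Y;\mathcal{E}_Y)$ are in degrees $i$ and $j+n$. So $i=j=0$, and $\mathcal{E}_Y$ has rank one. The unit is non-zero, and so is an isomorphism.
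\end{proof}

\section{Examples}\label{ex}
Before turning to $L$-classes, we describe one kernel explicitly, and prove Proposition \ref{nonzero}.

\vspace{10pt}
{\bf Example 1: $\C P^m$}

Let $X=\C P^m$ with $m\geq 2$, and let $Y$ be the dual projective space. The conormal bundle of the incidence hypersurface in $X\times Y$ is the graph of a contact transformation, whose quantization is the Radon transform. Here $\Lambda_x$ is the unit conormal bundle of a hyperplane $H_x\subset Y$.

Any twist is trivial on $Y\setminus H_x\cong\C^m$. The sheaf of Proposition \ref{key} is the extension by zero of the constant sheaf on this cell, and its endomorphisms are $H^*(\C^m;\Q)=\Q$. Without the twist, $\Q_{H_x}$ would be a second simple sheaf along $\Lambda_x$, so the uniqueness in Proposition \ref{key} would fail.

\vspace{10pt}
{\bf Example 2: $S^1\times K3\times\C P^j$}

Let $V$ be a K3 surface with a hyperk\"ahler metric, and let $J_s$, $s\in S^2$, be its sphere of complex structures. Over $S^2\times V$, the bundle $(TV,J_s)$ has first Chern class $2h$, where $h$ generates $H^2(S^2;\Z)$. Choose a map $f:S^1\times S^1\to S^2$ of degree one which is constant near $\{1\}\times S^1$. On $M=S^1\times V\times\C P^j$, with $u$ the co-ordinate on the circle, the bundles
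\begin{equation*}
E_t=(TV,J_{f(u,t)})\oplus T\C P^j,\qquad t\in S^1,
\end{equation*}
form a loop of almost contact structures.

This loop is constant near $u=1$. There we deform it, independently of $t$, so that it contains an overtwisted disc. By \cite[Theorem 1.2]{BEM}, the inclusion of contact structures into almost contact structures, both with a fixed overtwisted disc, is a weak homotopy equivalence. So we may assume that the $E_t$ are contact structures. Gray's theorem then gives a contactomorphism $\phi$ whose mapping torus is $M\times S^1$, with fibrewise contact distribution $E=(E_t)$. By \cite{EM}, its contact degree is
\begin{equation*}
\pm\int\limits_{M\times S^1}e^{c_1(E)/2}\hat{A}(M\times S^1)
=\pm\int\limits_{S^1\times S^1}f^*h\,\int\limits_V\hat{A}(V)\int\limits_{\C P^j}\Td(\C P^j)=\pm 2.
\end{equation*}
Replacing $\phi$ by its inverse if necessary, we obtain Proposition \ref{nonzero}.

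\begin{remark}
This $\phi$ commutes with no circle action which is elliptic in the sense of \cite{Fi}. Such an action would have no fixed points on the mapping torus, and the integral above would vanish.
\end{remark}

\section{$L$-classes of microlocal endomorphisms}
We write $\bK(\cC)$ for the connective algebraic $K$-theory spectrum of a small stable $\infty$-category $\cC$, and $\bL(\cD)$ for the symmetric $L$-theory spectrum of a stable $\infty$-category $\cD$ with duality \cite{CDH}. Both are tensored with $\Q$, so that we may regard them as complexes of $\Q$-vector spaces. For the category $\Perf(\Q)$ of finite complexes, the signature gives $\bL(\Q)=\bigoplus_{j\in\Z}\Q[4j]$. By Borel's theorem \cite{Bo} and localization, the homotopy groups of $\bK(\Q)$ are $\Q$ in degree zero, and are otherwise concentrated in odd degrees.

\subsection{Self-dual complexes}
For a compact subanalytic set $A$, let $\cD(A)$ be the category of constructible sheaves, with Verdier duality. For a subanalytic open subset $\Omega\subset A$, let $\cD(\Omega)=\cD(A)/\cD(A\setminus\Omega)$.

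The functor $A\mapsto\bL(\cD(A))$ satisfies excision, by the localization sequence in $L$-theory. It is homotopy invariant, since the product of a self-dual complex with an interval is a cobordism between its two ends. Subanalytic sets can be triangulated, so assembly \cite{WW} gives a natural equivalence
\begin{equation}\label{assembly}
\bL(\cD(\Omega))\simeq\RG(\Omega;\omega_\Omega)\otimes\bL(\Q),
\end{equation}
where $\omega_\Omega$ is the dualizing complex. For polyhedra this is due to Ranicki \cite{Ra} and Woolf \cite{Wo}.

By (\ref{assembly}), a complex $H\in\cD(\Omega)$ with a non-degenerate symmetric pairing $H\otimes H\to\omega_\Omega[-N]$ has an {\em $L$-class}
\begin{equation*}
L_*(H)\in\bigoplus_jH^{BM}_{N-4j}(\Omega;\Q).
\end{equation*}
It commutes with restriction to open subsets and with proper direct images. If $H$ is the constant sheaf on a closed oriented $N$-manifold $Z$, with $a\in\Q^\times$ times the usual pairing, then
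\begin{equation}\label{hirz}
L_*(H)={\rm sign}(a)\,\mathcal{L}(Z)\cap[Z],
\end{equation}
where $\mathcal{L}$ is Hirzebruch's class \cite{Ra,Wo}.

\subsection{From $K$-theory to $L$-theory}
For a small stable $\infty$-category $\cC$, let $\cC^e=\cC^{op}\otimes\cC$. Exchange of the two factors is a duality on $\cC^e$. Each object $F$ of $\cC$ gives a self-dual object $F\otimes F$, naturally with respect to equivalences. This construction is quadratic in $F$, but becomes linear in $L$-theory:

\begin{lemma}\label{KL}
The assignment $F\mapsto F\otimes F$ extends to a natural map $\bK(\cC)\to\bL(\cC^e)$.
\end{lemma}

\begin{proof}
$K$-theory is the universal additive invariant receiving a map from the space of objects \cite{BGT,HLS}. So we must show that $\cC\mapsto\bL(\cC^e)$ is additive.

Let $\cC$ have a semi-orthogonal decomposition into $\mathcal{A}$ and $\mathcal{B}$, with $\Hom(\mathcal{B},\mathcal{A})=0$. In $\cC^e$ we have
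\begin{equation*}
\Hom(F\otimes G,F'\otimes G')=\Hom(F',F)\otimes\Hom(G,G').
\end{equation*}
Thus $\cC^e$ has a semi-orthogonal decomposition into four pieces. The piece $\mathcal{I}=\mathcal{A}^{op}\otimes\mathcal{B}$ has no maps to the other three. The pieces $\mathcal{A}^e$ and $\mathcal{B}^e$ are mutually orthogonal and preserved by the duality, and the last piece is dual to $\mathcal{I}$. So $\mathcal{I}$ is isotropic, with $\mathcal{I}^\perp/\mathcal{I}=\mathcal{A}^e\times\mathcal{B}^e$. Reduction by an isotropic subcategory does not change $L$-theory \cite[\S 3.2]{CDH}, whence $\bL(\cC^e)\simeq\bL(\mathcal{A}^e)\oplus\bL(\mathcal{B}^e)$.
\end{proof}

\subsection{The case of a simple sheaf}
Let $P$ be a closed, connected, oriented manifold of dimension $N$, and let $\Gamma\subset S^*P$ be in general position. Let $S\subset T^*P$ be the union of $P$ and the cone over $\Gamma$, viewed as an open subset of its radial compactification. Let $K\in\Sh_\Gamma(P)$ be a simple, constructible twisted sheaf, and put $\cH=\mh(K,K)$.

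The characteristic cycle $\CC(K)\in H_N^{BM}(S;\Q)$ is by definition the composite
\begin{equation}\label{cc}
\Q_S\to\cH\to\omega_S[-N]
\end{equation}
of the unit and the trace \cite[\S 9.4]{KS}. We normalize its sign so that its multiplicity at a generic point $y\in P$ is the Euler characteristic $\chi(K_y)$.

\begin{theorem}\label{sig}
There are a non-degenerate symmetric pairing $\cH\otimes\cH\to\omega_S[-N]$ and a class $\ell\in H^*(P;\Q)$ such that
\begin{equation*}
L_*(\cH)=\ell\cap\CC(K).
\end{equation*}
\end{theorem}

We need some notation and two lemmas. Triangulate $\Gamma$ and $P$ so that $\pi$ is simplicial \cite{Ha}. Take the triangulation fine enough that every locally defined sheaf with microsupport in $S$ is locally constant on the open simplices \cite[\S\S 8.3, 8.4]{KS}. Then $S$ is divided into cells $\sigma$ and $\rho\times\R_{>0}$, where $\sigma$ and $\rho$ are open simplices of $P$ and $\Gamma$. Let $\Omega_\sigma$ and $\Omega_\rho$ be the open stars of these cells in $S$, and let $U_\sigma=\Omega_\sigma\cap P$. Since $\pi$ is injective on each simplex,
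\begin{equation}\label{stars}
\Omega_\sigma\setminus P=\coprod_{\pi(\rho)=\sigma}\Omega_\rho.
\end{equation}
A sheaf on $S$ which is locally constant on the cells is the same thing as a diagram indexed by the poset of cells, its value on a cell being the sections over the star.

Let $\cC_\sigma$ be the category of twisted sheaves on $U_\sigma$ with microsupport in $S$ and stalks in $\Perf(\Q)$. Let $\cC^0_\sigma\subset\cC_\sigma$ consist of the locally constant sheaves. Let $\cC_\rho$ be the Verdier quotient of $\cC_{\pi(\rho)}$ by the sheaves whose microsupport misses $\Omega_\rho$. Under restriction these categories form a diagram $\cC_\bullet$. The support of $\mh(F,G)$ lies in both microsupports, so $\mh$ defines a map of diagrams
\begin{equation}\label{functor}
\cC^e_\bullet\to\cD(\Omega_\bullet).
\end{equation}

\begin{lemma}\label{local}
We have $\cC_\sigma/\cC_\sigma^0\simeq\prod_{\pi(\rho)=\sigma}\cC_\rho$. On every cell, $\Hom_{\cC_\bullet}(F,G)=\RG(\Omega_\bullet;\mh(F,G))$.
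\end{lemma}

\begin{proof}
The twist is trivial on the contractible set $U_\sigma$, so $\cC^0_\sigma\simeq\Perf(\Q)$. Sections over $U_\sigma$ are stalks at any $y\in\sigma$.

Modulo $\cC^0_\sigma$, an object $G$ is isomorphic to the cone of the map to $G$ from the constant sheaf with stalk $G_y$. We may therefore assume $G_y=0$. Then there are no maps from $\cC^0_\sigma$ to $G$, so $\Hom(F,G)$ is unchanged in the quotient. Also $(D'F\otimes G)_y=0$, so (\ref{sato}) and (\ref{stars}) give
\begin{equation*}
\Hom(F,G)=\bigoplus_{\pi(\rho)=\sigma}\RG(\Omega_\rho;\mh(F,G)).
\end{equation*}
As $\Gamma$ is smooth and $\Omega_\rho$ is contractible, the summand indexed by $\rho$ is the complex of maps between the microstalks of $F$ and $G$. Hence the microstalk functors embed $\cC_\sigma/\cC^0_\sigma$ fully faithfully in $\prod_\rho\Perf(\Q)$.

The image of $K$ generates this product under cones and direct summands. Moreover, $\cC_\sigma/\cC^0_\sigma$ is idempotent complete by Thomason's criterion, because $\cC_\sigma$ is idempotent complete and $K_{-1}(\Q)=0$. So the embedding is an equivalence. It identifies $\cC_\rho$ with the factor indexed by $\rho$, and both statements follow.
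\end{proof}

\begin{lemma}\label{dual}
Give $\cD(\Omega_\bullet)$ the duality $D_N=\sHom(\,\cdot\,,\omega_S[-N])$. Then (\ref{functor}) can be made a map of diagrams of categories with duality.
\end{lemma}

\begin{proof}
By \cite[Proposition 8.4.14]{KS} there is a natural isomorphism
\begin{equation*}
\beta:\mh(G,F)\to D_N\,\mh(F,G).
\end{equation*}
It is built from the six operations, so it is defined on $\infty$-categories \cite{Vo} and commutes with restriction. Transposition $\beta\mapsto\beta^t$ is an action of $\Z/2$ on the spectrum of such natural transformations, taken over the whole diagram. We need an invertible homotopy fixed point. The spectrum is rational, so $\frac12(\beta+\beta^t)$ defines a homotopy fixed point. It will be invertible if $\vartheta=\beta^{-1}\beta^t$ is unipotent on the cohomology of every stalk.

By Lemma \ref{local}, on each cell $\vartheta$ is an automorphism of the bifunctor $\Hom_{\cC_\bullet}$. By Yoneda's lemma it is given by composition with automorphisms $z_F$ of the objects $F$, natural in $F$ and compatible with restriction.

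For $F=\Q$ in $\cC_\sigma$ we have $z_F=1$, since a pairing on a sheaf of rank one in degree zero is symmetric. For any $F\in\cC_\sigma$, naturality then shows that $z_F$ is the identity on the cohomology of the stalk $\Hom(\Q,F)$. By restriction the same holds for all stalks, so $z_F-1$ is nilpotent. Every object of $\cC_\rho$ comes from $\cC_{\pi(\rho)}$, so $z_F-1$ is nilpotent there also.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sig}]
The restrictions of $K$ form a compatible family of objects of $\cC_\bullet$, so Lemma \ref{dual} provides the pairing on $\cH$. Let $\cK$ be the sheaf on $S$ given by the diagram $\bK(\cC_\bullet)$. Then $K$ defines a class $[K]\in H^0(S;\cK)$. By Lemmas \ref{KL} and \ref{dual} and (\ref{assembly}), there is a map of sheaves
\begin{equation*}
\lambda:\cK\to\omega_S[-N]\otimes\bL(\Q),\qquad\text{with}\quad\lambda[K]=L_*(\cH).
\end{equation*}
For $\alpha\in H^*_c(S;\Q)$ we therefore have
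\begin{equation}\label{pairing}
\langle\alpha,L_*(\cH)\rangle=\int\limits_S\lambda(\alpha\cup[K]),\qquad\text{where}\quad\alpha\cup[K]\in H^*_c(S;\cK).
\end{equation}

Let $i:P\to S$ and $j:S\setminus P\to S$ be the inclusions, and let $\cK_0$ be the locally constant sheaf on $P$ given by $\sigma\mapsto\bK(\cC^0_\sigma)$. Lemma \ref{local}, (\ref{stars}) and the localization theorem for $K$-theory \cite{HLS} give a triangle
\begin{equation*}
i_*\cK_0\to\cK\to j_*j^*\cK.
\end{equation*}
The last term is the direct image of a sheaf on $\Gamma\times[0,\infty)$ which is constant along the rays, so it has no compactly supported cohomology. Hence
\begin{equation}\label{compact}
H^*_c(S;\cK)\cong H^*(P;\cK_0),
\end{equation}
and only the restriction of $\lambda$ to $\cK_0$ enters (\ref{pairing}).

We claim that this restriction factors through the Euler characteristic $\chi:\cK_0\to\Q_P$. The twist cancels in $(\cC^0_\sigma)^e$, which is canonically $\Perf(\Q)$. So the restriction factors through the map of Lemma \ref{KL}, from $\cK_0$ to the constant sheaf $\bL(\Q)$. This map depends only on the gerbe, and so is pulled back from the classifying space $K(\Q^\times,2)$ of gerbes.

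The rational homology of $K(\Q^\times,2)$ is concentrated in even degrees, while the fibre of $\chi$ has homotopy groups only in odd degrees. Hence the homology of $K(\Q^\times,2)$ with coefficients in this fibre is concentrated in odd degrees. Since $\bL(\Q)$ is concentrated in even degrees, every map from the fibre to the constant sheaf $\bL(\Q)$ is zero. This proves the claim.

The resulting map $\Q_P\to\omega_P[-N]\otimes\bL(\Q)$ is a class $\ell\in H^{4*}(P;\Q)$. Let $r(\alpha)\in H^*(P;\Q)$ be the image of $\alpha\cup[K]$ under (\ref{compact}) and $\chi$. The map $r$ preserves degrees and is linear over $H^*(P;\Q)$, and (\ref{pairing}) becomes
\begin{equation*}
\langle\alpha,L_*(\cH)\rangle=\int\limits_P\ell\, r(\alpha)=\int\limits_P r(\ell\alpha).
\end{equation*}
Thus $L_*(\cH)=\ell\cap c$, where $c\in H_N^{BM}(S;\Q)$ is defined by $\langle\alpha,c\rangle=\int_Pr(\alpha)$.

It remains to identify the top-dimensional cycle $c$. If $\alpha$ is supported in an open $N$-simplex of $P$ containing $y$, then $r(\alpha)=\chi(K_y)\alpha$. So $c$ and $\CC(K)$ have the same multiplicities on $P$. As $\Gamma$ is connected, their difference is a constant multiple of the cone over $\Gamma$. By general position the front has a point with a single smooth sheet, and there this cone has non-zero boundary. Since the difference is a cycle, it is zero.
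\end{proof}

\begin{corollary}\label{kills}
The class $L_*(\cH)$ vanishes on the kernel of the map $H^*_c(S;\Q)\to H^*_c(S;\cH)$ induced by the unit.
\end{corollary}

\begin{proof}
By (\ref{cc}), $\CC(K)$ vanishes on this kernel, and the kernel is preserved by multiplication by $\ell$.
\end{proof}

\section{Calculation of the index}
We return to the kernel $K$ of Section \ref{kernel}, with $P=X\times Y$ and $N=2n$. Cohomology has rational coefficients unless others are shown.

\subsection{The simply connected case}
\begin{proof}[Proof of Theorem \ref{top}]
Let $\overline{S}=S\cup\Gamma$ be the radial compactification of $S$. Using $r_X$ to identify $\Gamma$ with $S^*X$, form the compact space
\begin{equation*}
Z'=D^*X\cup_{\Gamma}\overline{S}.
\end{equation*}
Near $\Gamma$ the sheaf $\cH$ is constant of rank one, and its pairing is a constant multiple of the usual one. So $\cH$ extends, by the constant sheaf on $D^*X$, to a self-dual complex $\cH'$ on $Z'$ with a unit $\Q_{Z'}\to\cH'$. After changing the sign of the pairing if necessary, the multiple is positive on $D^*X$.

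The maps $r_Y$ and $r_X$ extend by the identity of $D^*X$ to
\begin{equation*}
f:Z'\to Z_\phi,\qquad g:Z'\to Z_{\rm id}.
\end{equation*}
By Proposition \ref{push}, the unit identifies $f_*\cH'$ and $g_*\cH'$ with constant sheaves. Hence, by (\ref{hirz}),
\begin{equation}\label{two}
f_*L_*(\cH')=\mathcal{L}(Z_\phi)\cap[Z_\phi],\qquad g_*L_*(\cH')=\mathcal{L}(Z_{\rm id})\cap[Z_{\rm id}].
\end{equation}

Let $I$ be the kernel of the unit $H^*(Z')\to H^*(Z';\cH')$. This is a map of $H^*(Z')$-modules, so $I$ is an ideal. Its composites with $f^*$ and with $g^*$ are bijective, again by Proposition \ref{push}. We obtain ring isomorphisms
\begin{equation*}
H^*(Z_\phi)\xrightarrow{\ f^*\ }H^*(Z')/I\xleftarrow{\ g^*\ }H^*(Z_{\rm id}),
\end{equation*}
and we let $\Theta=(g^*)^{-1}f^*$.

Next we show that $L_*(\cH')$ vanishes on $I$. An element of $I$ restricts to zero on $D^*X$, where $\cH'$ is the constant sheaf. So it is the image of some $\alpha\in H^*_c(S)$. The image of $\alpha$ in $H^*_c(S;\cH)$ maps to zero in $H^*(Z';\cH')$, and hence is the coboundary of a class $\gamma\in H^{*-1}(D^*X)$. Subtracting from $\alpha$ the coboundary of $\gamma$ in $H^*_c(S)$, we may assume that $\alpha$ maps to zero in $H^*_c(S;\cH)$. The value of $L_*(\cH')$ on our element is $\langle\alpha,L_*(\cH)\rangle$, which is zero by Corollary \ref{kills}.

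For every $\alpha\in H^*(Z_\phi)$ we have $f^*\alpha-g^*\Theta(\alpha)\in I$. With (\ref{two}), this gives
\begin{equation*}
\int\limits_{Z_\phi}\alpha\,\mathcal{L}(Z_\phi)=\int\limits_{Z_{\rm id}}\Theta(\alpha)\,\mathcal{L}(Z_{\rm id}).
\end{equation*}
Taking $\alpha$ of top degree shows that $\Theta$ preserves the fundamental class. Poincar\'e duality then gives $\Theta(\mathcal{L}(Z_\phi))=\mathcal{L}(Z_{\rm id})$. The rational Pontryagin classes are universal polynomials in the components of $\mathcal{L}$, so $\Theta$ preserves them too.
\end{proof}

\subsection{Finite fundamental groups}
\begin{proof}[Proof of Theorem \ref{main}]
Since $n\geq 4$, the manifolds $X$, $M$, $Y$ and $Z_\phi$ have the same finite fundamental group. In particular $H^1(M;\C)=0$. The class $\theta$ in (\ref{AW}) vanishes on both halves of $Z_\phi$, so it is zero by the Mayer--Vietoris sequence. Thus
\begin{equation*}
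\ind(\Phi)=\pm\int\limits_{Z_\phi}\hat{A}(Z_\phi).
\end{equation*}

The transformation $\phi$ lifts to a contact transformation $\tilde\phi:S^*\tilde{X}\to S^*\tilde{Y}$ for the universal covers, and $Z_{\tilde\phi}$ is a finite cover of $Z_\phi$. By Theorem \ref{top}, $Z_{\tilde\phi}$ has the same Pontryagin numbers as the double of $D^*\tilde{X}$. This double is the boundary of $D^*\tilde{X}\times[0,1]$, so these numbers are zero. Pontryagin numbers are multiplicative under finite covers, and therefore $\ind(\Phi)=0$. The existence of a unitary quantization follows by \cite{We1}.
\end{proof}

\end{document}
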